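# Guessing hitting sets: 3-colouring and representation-free algorithms beyond $H$-graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $H$-graph has few pairwise anticomplete holes, and it decomposes along cuts that are crossed by few pairwise anticomplete edges. We show that packing bounds of this kind lead to efficient algorithms without any representation of the graph. Our tool is an Erdős–Pósa-type theorem: a family of small connected sets with no large anticomplete subfamily has a hitting set that almost avoids an unknown sparse solution and belongs to a short computable list. Our main application is that List 3-Colouring is polynomial-time solvable on $J$-free graphs whenever every component of $J$ is a path on at most seven vertices. This settles the open case $J=2P_4$. In fact, we reduce the problem for every linear forest to the problem for its longest component. We also solve List 3-Colouring in polynomial time on graphs with a bounded number of pairwise anticomplete cycles, and in time $n^{O(\log n)}$ on graphs with no long induced cycle. Finally, we solve Independent Set, Feedback Vertex Set and their CMSO$_2$ generalizations on graphs of bounded sim-width, without a decomposition, in time $n^{O(\log n)}$, and in polynomial time if some split graph is excluded.

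## 1 Introduction

Many hard problems become tractable on interval graphs, and one would like to know how far this class can be enlarged before tractability is lost. We prove new algorithmic results for classes that are far larger and are defined by packing conditions only. We first explain how these conditions arise.

**Our Framework.** For a multigraph $H$, an *$H$-graph* is an intersection graph of connected vertex sets in a subdivision of $H$. Bonomo-Braberman, Brettell, Köhler, Munaro and Paulusma [6] compared several subclasses of $H$-graphs in search of the algorithmically right generalization of proper interval graphs. Their algorithms take a representation as part of the input. For FO Model Checking, the hereditary tractable classes have since been characterized by Dreier, Mählmann and Toruńczyk [13]. We consider problems with solutions of unbounded size, where much less is known.

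Two vertex sets are *anticomplete* if they are disjoint and no edge joins them.

**Definition 1.** A *$(k,t)$-family* in a graph is a family of connected vertex sets, each of size at least $2$ and at most $t$, that has no $k+1$ pairwise anticomplete members.

Packing conditions occur in $H$-graphs in two ways.

First, an $H$-graph has at most $|V(H)|$ pairwise anticomplete holes, since the representation of each hole uses a vertex of $H$. One may therefore ask whether algorithms for graphs *without* some obstruction extend to graphs with *few anticomplete copies* of it.

For 3-Colouring this is a well-studied problem. The problem is NP-complete on $J$-free graphs unless $J$ is a *linear forest*, that is, a disjoint union of paths (see [16]). List 3-Colouring is polynomial-time solvable on $P_7$-free graphs [5], on $(P_3+P_4)$-free graphs [19] and on $(P_6+rP_3)$-free graphs [9]. To our knowledge, the smallest open cases are $J=2P_4$ and $J=P_8$ [17]. The best known bound for a general linear forest is $n^{O(\log^2 n)}$ [23].

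Second, $H$-graphs have bounded mim-width [14], and hence bounded sim-width [18].

**Definition 2.** A *branch decomposition* of $G$ is a rooted binary tree with leaf set $V(G)$. We write $V_x$ for the set of leaves below a node $x$. The *sim-width* of $G$ is the least $k$ for which $G$ has a branch decomposition such that, for every node $x$, the edges between $V_x$ and $V(G)\setminus V_x$ form a $(k,2)$-family.

Sim-width is NP-hard to compute even when it is bounded by a constant [2]. Without a decomposition, the best known algorithm for Independent Set on graphs of sim-width $k$ takes time $n^{O(k\log^2 n)}$ [3]. See also [24] for recent work on sparse induced subgraphs in this setting.

Both settings lead to the following question.

*Can a bound on the number of pairwise anticomplete objects be exploited directly, without a representation or a decomposition?*

**Our Results.** A set $S$ is *shattered* by a set $T$ if every subset of $S$ equals $N(v)\cap S$ for some $v\in T$. The *split dimension* $\operatorname{sd}(G)$ is the least integer $d\ge1$ such that $|S|\le d$ whenever $S$ is shattered by $T$ and at least one of $S,T$ is independent. Every graph on $n\geq 2$ vertices has $\operatorname{sd}(G)\le\log_2 n$.

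In Section 3 we prove our main tool. Note that the list $\mathcal F$ depends on neither $\mathcal B$ nor $X$.

**Theorem 3.** *Given integers $k,t,d\geq 1$ and $r\ge0$ and an $n$-vertex graph $G$ with $\operatorname{sd}(G)\le d$, one can compute in time $n^{O((r+1)dk^2t^4)}$ a list $\mathcal F$ of vertex sets with the following property. For every $(k,t)$-family $\mathcal B$ and every set $X$ inducing an $r$-degenerate subgraph, some $F\in\mathcal F$ meets every member of $\mathcal B$ and satisfies $|F\cap X|\le 64rkt^2$.*

In Section 4 we transfer this tool to colourings and obtain our main result.

**Theorem 4.** *Let $J$ be a linear forest whose components have at most $t$ vertices each, where $t\ge2$. List 3-Colouring on $J$-free graphs reduces in polynomial time to polynomially many instances of List 3-Colouring on $P_t$-free graphs.*

Hence only connected graphs $J$ remain to be classified. Combining Theorem 4 with the algorithm for $P_7$-free graphs [5] yields the following.

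**Corollary 5.** *For every $s\ge1$, List 3-Colouring is polynomial-time solvable on $sP_7$-free graphs, and in particular on $2P_4$-free graphs.*

The same method applies to cycles, for which a quasi-polynomial algorithm for 3-Colouring was known [4].

**Theorem 6.** *For every $s\ge1$, List 3-Colouring is polynomial-time solvable on graphs with no $s$ pairwise anticomplete cycles.*

We do not obtain a polynomial-time algorithm for $P_t$-free graphs with $t\ge8$. However, in Section 5 we remove a logarithmic factor from the exponent. We do so even for the larger class of *$C_{>t}$-free* graphs, which have no induced cycle on more than $t$ vertices.

**Theorem 7.** *For every $t\ge3$, List 3-Colouring can be solved in time $n^{O(\log n)}$ on $C_{>t}$-free graphs. Weighted Independent Set can be solved on these graphs in time $n^{O(\log^2 n)}$.*

In Section 6 we turn to sim-width. Fix $r\ge0$ and a CMSO$_2$ sentence $\psi$. The problem $(r,\psi)$-MWIS asks, for a graph with integer vertex weights, for a heaviest set $X$ such that $G[X]$ has treewidth at most $r$ and satisfies $\psi$. It captures the weighted versions of Independent Set, Feedback Vertex Set, Induced Matching and Longest Induced Path.

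**Theorem 8.** *For all $r$ and $\psi$ there is a function $g$ with the following property. Given $k,d\ge1$ and an $n$-vertex graph of sim-width at most $k$ and split dimension at most $d$, one can solve $(r,\psi)$-MWIS in time $g(k)\cdot n^{O(k^2d)}$. No decomposition is required.*

**Corollary 9.** *On every class of bounded sim-width, $(r,\psi)$-MWIS can be solved in time $n^{O(\log n)}$. If the class excludes some split graph as an induced subgraph, then it can be solved in polynomial time.*

Split graphs have unbounded mim-width [21]. So the second statement applies to all classes of $H$-graphs and of bounded thinness considered in [6]. It also applies to classes of unbounded mim-width, such as cocomparability graphs [18].

| Problem | Graph class | Previous bound | This paper |
|---|---|---|---|
| 3-Colouring | $2P_4$-free, $sP_7$-free | $n^{O(\log^2n)}$ [23] | polynomial |
| 3-Colouring | no $s$ anticomplete cycles | quasi-polynomial [4] | polynomial |
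| 3-Colouring | $P_t$-free | $n^{O(\log^2n)}$ [23] | $n^{O(\log n)}$ |
| Independent Set | $C_{>t}$-free | $n^{O(\log^3n)}$ [15] | $n^{O(\log^2n)}$ |
| Independent Set | bounded sim-width | $n^{O(\log^2n)}$ [3] | $n^{O(\log n)}$ |

*Table 1. Running times when only the graph is given.*

Several of our ingredients come from earlier work. Bousquet, Lagoutte and Thomassé [7] combined duality with VC-dimension to separate cliques from independent sets in graphs that exclude a split graph. Moran and Yehudayoff [22] used a similar combination for sample compression. The fact that any two 2-element lists of colours intersect also drives the branching in [23]. The dynamic programming in Section 6 adapts the container method of Abrishami et al. [1], and it follows Chen and Dalmau [8] in using the decomposition only in the analysis.

## 2 Preliminaries

**Basic graph terminology.** Input graphs are simple and have $n\ge2$ vertices. For a vertex set $S$, we write $N(S)$ for the set of *all* vertices with a neighbour in $S$. Thus $S\subseteq N(S)$ if $S$ is connected and $|S|\ge2$. A graph is *$J$-free* if it has no induced copy of $J$. We write $sJ$ for the disjoint union of $s$ copies of $J$. A *split graph* has a vertex partition into a clique and an independent set.

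An $r$-degenerate graph is $(r+1)$-colourable and has an orientation with out-degrees at most $r$. In List 3-Colouring, each vertex has a list contained in $\{1,2,3\}$, and we seek a proper colouring that respects the lists. A *precolouring* is a partial map from $V(G)$ to $\{1,2,3\}$.

**Set systems and fixed points.** We use three standard results.

- *Sauer–Shelah lemma.* A set system of VC-dimension at most $d$ has at most $(ez/d)^d$ traces on any set of at most $z$ elements, where $z\ge d\geq 1$.
- *Sampling theorem* (see [20]). Consider a set system of VC-dimension at most $d$, where $d\ge1$, on a finite probability space, and let $0<\alpha<1$. There is a non-empty sequence of $O(d/\alpha^2)$ elements of the support in which the frequency of every set differs from its probability by at most $\alpha$.
- *Kakutani's theorem.* Let $K$ be a non-empty compact convex subset of a Euclidean space. If $\Phi$ assigns a non-empty convex subset of $K$ to each point of $K$ and has a closed graph, then $x\in\Phi(x)$ for some $x$.

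**Split dimension.** The next lemma explains the name.

**Lemma 10.** *For every split graph $J_1$ and bipartite graph $J_2$, the graphs that are both $J_1$-free and $J_2$-free have bounded split dimension.*

*Proof.* Let $J_1$ and $J_2$ have at most $a$ vertices each. Let $z$ be such that every graph on $z$ vertices has a clique or an independent set of size $2a$. Suppose that $S$ is shattered by $T$, that one of them is independent, and that $|S|= 2^z$.

We claim that some set of size $z$ is shattered by an independent set $Y$. This is clear if $T$ is independent. If $S$ is independent, index its vertices by the subsets of $\{1,\dots,z\}$. Choose $v_i\in T$ adjacent to exactly those vertices of $S$ whose index contains $i$. Then $S$ shatters $\{v_1,\dots,v_z\}$.

Hence $Y$ shatters a clique or an independent set $Z$ of size $2a$. Let $J=J_1$ in the first case and $J=J_2$ in the second. Identify the clique of $J_1$, or one side of $J_2$, with a set $Z'\subseteq Z$. Every subset of $Z'$ is the trace of at least $2^a\ge2a$ vertices of $Y$, and at least $a$ of these lie outside $Z'$. So we can extend $Z'$ to an induced copy of $J$, a contradiction. ∎

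**Definable sets.** Let $Q_1,\dots,Q_h$ be vertex sets with $h\le\ell$ and $\sum_i|Q_i|\le\ell$, and let $1\le\theta\le\ell$. The vertices that lie in $N(Q_i)$ for at least $\theta$ indices $i$ form a *threshold set of length $\ell$*. A set is *$\ell$-definable* if it is the union of two threshold sets of length $\ell$. All $\ell$-definable sets can be listed in time $n^{O(\ell)}$.

## 3 The Proof of Theorem 3

An *$m$-selector* in $G$ is a map $Q$ that assigns to each $W\subseteq V(G)$ a subset $Q(W)\subseteq W$ of size at most $m$. Selectors occur only in the analysis and are never computed.

A set $D\subseteq V(G)$ *$\delta$-spreads* $Q$ if there are sets $W_1,\dots,W_h$, with $h\geq 1$, such that

- every $W_i$ contains $V(G)\setminus D$, and
- every $v\notin D$ lies in $N(Q(W_i))$ for fewer than $\delta h$ indices $i$.

We are now ready to prove our key lemma.

**Lemma 11.** *Let $\operatorname{sd}(G)\le d$, let $G[X]$ be $r$-degenerate, let $Q$ be an $m$-selector with $m\ge1$, and let $0<\delta\le1$. Then some $\ell$-definable set $F$ with $|F\cap X|\le64rm/\delta$ $\delta$-spreads $Q$, where $\ell=O((r+1)dm^2/\delta^2)$.*

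*Proof.* Put $\varepsilon=\delta/(4m)$ and $b=1+\lfloor 8r/\varepsilon\rfloor$. Let $\Lambda$ be the set of functions $\lambda\colon X\to[0,1/b]$ of total weight at most $1$. The *load* of a vertex $v$ under $\lambda$ is $\lambda(N(v)\cap X)$.

Call $W\subseteq V(G)$ *$\lambda$-admissible* if all vertices in $W$ have load at most $\varepsilon$ and all vertices outside $W$ have load at least $\varepsilon$. Such a set always exists. For a probability distribution $p$ on the subsets of $V(G)$, put
$$y_p(v)=\Pr_{W\sim p}\bigl[v\in N(Q(W))\bigr].$$

Map each pair $(\lambda,p)$ to the set of all pairs $(\lambda',p')$ such that $\lambda'$ maximizes $\sum_{x\in X}\lambda'(x)y_p(x)$ over $\Lambda$, and $p'$ is supported on $\lambda$-admissible sets. The values of this map are non-empty and convex. Its graph is closed, because the objective is continuous and, for each fixed $W$, admissibility is a closed condition on $\lambda$.

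By Kakutani's theorem there is a fixed point $(\lambda,p)$. Every vertex selected from an admissible set has load at most $\varepsilon$, so
$$\sum_{x\in X}\lambda(x)y_p(x)\le \mathop{\mathbb E}_{W\sim p}\sum_{u\in Q(W)}\lambda(N(u)\cap X)\le m\varepsilon=\delta/4.$$

We make two observations.

**(1)** *At most $8r/\varepsilon$ vertices $x\in X$ have $y_p(x)>\delta/4$.*

Otherwise there are $b$ such vertices. Giving each of them weight $1/b$ contradicts the maximality of $\lambda$.

**(2)** *At most $8r/\varepsilon$ vertices of $X$ have load at least $\varepsilon/4$.*

Orient $G[X]$ with out-degrees at most $r$. The out-neighbours of a vertex contribute at most $r/b\le\varepsilon/8$ to its load. So each vertex counted in (2) receives at least $\varepsilon/8$ from its in-neighbours. The contributions of in-neighbours, summed over all vertices of $X$, are at most $r$. This proves (2).

We now construct two threshold sets. Extend $\lambda$ to a probability distribution by putting the missing weight on a dummy element with no neighbours. As $G[X]$ is $(r+1)$-colourable, the sets $N(v)\cap X$, for $v\in V(G)$, form a system of VC-dimension at most $(r+1)d$. Apply the sampling theorem with $\alpha=\varepsilon/4$. Let $F_1$ consist of the vertices adjacent to at least an $\varepsilon/2$ fraction of the sample.

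Then $F_1$ is a threshold set of length $O((r+1)d/\varepsilon^2)$. It contains every vertex of load at least $\varepsilon$, and all its vertices have load at least $\varepsilon/4$.

Next consider the sets $\{W:x\in N(Q(W))\}$, for $x\in X$. If they shatter $j\ge d$ sets $W$, then the vertices of $X$ have at least $2^j$ distinct neighbourhoods in a set of at most $jm$ vertices. Applying the Sauer–Shelah lemma to each colour class of $G[X]$ gives
$$2^j\le(r+1)(ejm/d)^d.$$
Hence this system has VC-dimension $O(d\log(2m)+\log(r+1))$. Apply the sampling theorem to $p$ with $\alpha=\delta/4$, and let $W_1,\dots,W_h$ be the sample. Let $F_2$ consist of the vertices that lie in $N(Q(W_i))$ for at least $\delta h$ indices $i$.

Then $F_2$ is a threshold set of length $hm=O((r+1)dm^2/\delta^2)$. Every $x\in F_2\cap X$ has $y_p(x)\ge3\delta/4$.

Put $F=F_1\cup F_2$. By (1) and (2), we have $|F\cap X|\le16r/\varepsilon=64rm/\delta$. A vertex outside $F_1$ has load less than $\varepsilon$, so it belongs to each of the admissible sets $W_i$. By the definition of $F_2$, the sets $W_1,\dots,W_h$ show that $F$ $\delta$-spreads $Q$. ∎

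**Lemma 12.** *For every $(k,t)$-family $\mathcal B$ there is a $kt$-selector $Q$ such that every set that $(1/t)$-spreads $Q$ meets all members of $\mathcal B$.*

*Proof.* Let $Q(W)$ be the union of a maximal collection of pairwise anticomplete members of $\mathcal B$ contained in $W$. Then $Q(W)\subseteq N(Q(W))$. By maximality, every member of $\mathcal B$ contained in $W$ meets $N(Q(W))$.

Suppose that $W_1,\dots,W_h$ show that $D$ $(1/t)$-spreads $Q$, and that $B\in\mathcal B$ avoids $D$. Then $B\subseteq W_i$, and so $B$ meets $N(Q(W_i))$, for every $i$. Hence some vertex of $B$ lies in at least $h/t$ of these sets, a contradiction. ∎

Theorem 3 follows by applying Lemma 11 to this selector, with $m=kt$ and $\delta=1/t$, and listing all $\ell$-definable sets.

## 4 The Proofs of Theorems 4 and 6

The next lemma is the only place where it matters that there are exactly three colours.

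**Lemma 13.** *Fix a bipartite graph $J$, an integer $m\geq 1$ and $0<\delta\le1$. Given a $J$-free graph $G$, one can compute in polynomial time a list $\mathcal P$ of precolourings with the following property. For every proper 3-colouring $f$ of $G$ and every $m$-selector $Q$, the colouring $f$ extends a member of $\mathcal P$ whose domain $\delta$-spreads $Q$.*

*Proof.* Let $\widehat G=3G$. We write its vertices as pairs $(v,c)$ with $c\in\{1,2,3\}$, where $(u,c)$ is adjacent to $(v,c)$ whenever $uv\in E(G)$.

Let $J'$ be a connected bipartite graph that contains $J$ as an induced subgraph. If $G$ is 3-colourable, then $\widehat G$ is $K_4$-free and $J'$-free. By Lemma 10, its split dimension is then at most a constant $d$ that depends only on $J$. Let $\ell$ be the constant given by Lemma 11 for $d$, $r=0$, $2m$ and $\delta/2$.

For each $\ell$-definable set $F$ of $\widehat G$, define a precolouring $f_F$ by setting $f_F(v)=c$ if $(v,c)$ is the only copy of $v$ outside $F$. Let $\mathcal P$ consist of these precolourings.

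Let $f$ and $Q$ be given. The set $X=\{(v,f(v)):v\in V(G)\}$ is independent in $\widehat G$. For $\widehat W\subseteq V(\widehat G)$, let $W$ be the set of vertices of $G$ with at least two copies in $\widehat W$. Let $\widehat Q(\widehat W)$ consist of two copies in $\widehat W$ of each vertex of $Q(W)$. This defines a $2m$-selector in $\widehat G$.

By Lemma 11, some $\ell$-definable set $F$ disjoint from $X$ $(\delta/2)$-spreads $\widehat Q$. Let $\widehat W_1,\dots,\widehat W_h$ show this. As $F\cap X=\varnothing$, the colouring $f$ extends $f_F$.

Let $v$ lie outside the domain of $f_F$. Since $(v,f(v))\notin F$, the vertex $v$ has at least two copies outside $F$; fix two of them. They belong to every $\widehat W_i$, so $v$ belongs to every $W_i$.

Suppose that $v$ has a neighbour $u\in Q(W_i)$. Any two 2-element subsets of $\{1,2,3\}$ intersect. So one of the two fixed copies of $v$ is adjacent to a copy of $u$ in $\widehat Q(\widehat W_i)$. For each fixed copy, this happens for fewer than $\delta h/2$ indices. Hence $v\in N(Q(W_i))$ for fewer than $\delta h$ indices, as required. ∎

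A precolouring with domain $D$ is *valid* if it is proper and respects the lists. Its *residual instance* is $G-D$, where each vertex loses from its list the colours of its neighbours in $D$. A valid precolouring extends to a solution if and only if its residual instance has a solution.

*Proof of Theorem 4.* Let $J$ have $s$ components, and let $G$ be $J$-free. As $J$ is an induced subgraph of $sP_t$, the vertex sets of the induced copies of $P_t$ in $G$ form an $(s,t)$-family.

Compute $\mathcal P$ by Lemma 13 with $m=st$ and $\delta=1/t$. Output the residual instances of those valid members of $\mathcal P$ whose uncoloured vertices induce a $P_t$-free graph.

If one of these instances has a solution, then so does the input. Conversely, let $f$ be a solution of the input. By Lemmas 12 and 13, $f$ extends a member of $\mathcal P$ whose domain meets every induced $P_t$. Its residual instance is output and has a solution. ∎

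For Theorem 6 we need the following result.

**Theorem 14** (Bonamy et al. [4]). *For fixed $s$ and $q$, every $n$-vertex graph with no $s$ pairwise anticomplete cycles and no $K_{q,q}$ subgraph has treewidth $O(\log n)$.*

*Proof of Theorem 6.* The input graph is $sC_4$-free, and its induced 4-cycles form an $(s,4)$-family. As above, Lemmas 12 and 13 reduce the problem to polynomially many instances on $C_4$-free induced subgraphs. We discard those that contain $K_4$.

The remaining graphs have no $K_{4,4}$ subgraph. Indeed, each side of such a subgraph would contain two non-adjacent vertices, giving an induced $C_4$. By Theorem 14, these graphs have treewidth $O(\log n)$. List 3-Colouring can be solved in time $2^{O(w)}n^{O(1)}$ on graphs of treewidth $w$, so the theorem follows. ∎

## 5 The Proof of Theorem 7

Fix $t\ge3$ and put $\delta=1/(30t+30)$. We use the following form of Gyárfás' path argument.

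**Lemma 15** ([10]; see also [15]). *Every connected $C_{>t}$-free graph $G'$ has a connected set $Q$ of at most $t$ vertices such that every component of $G'-(Q\cup N(Q))$ has at most $|V(G')|/2$ vertices.*

We find long induced cycles by the following observation, which follows by taking a shortest path through $Y$.

**Observation 16.** *Let $p_1\cdots p_{t+1}$ be an induced path. Let $Y$ be a connected set, disjoint from this path, that is anticomplete to $\{p_2,\dots,p_t\}$ and contains neighbours of both $p_1$ and $p_{t+1}$. Then there is an induced cycle on more than $t$ vertices.*

**Lemma 17.** *Let $G$ be an $n$-vertex $C_{>t}$-free graph. Let $\mathcal D$ be a collection of vertex sets such that every $(t+1)$-selector is $\delta$-spread by some member of $\mathcal D$. Then there are $D,D'\in\mathcal D$ such that every component of $G-(D\cup D')$ has at most $0.9n$ vertices.*

*Proof.* By Lemma 15 there is a selector $Q$ such that each $Q(W)$ is either empty or connected of size between $2$ and $t$, and every component of $G[W]-N(Q(W))$ has at most $n/2$ vertices. (If Lemma 15 returns a single vertex, add a neighbour.) Let $D\in\mathcal D$ $\delta$-spread $Q$, as shown by $W_1,\dots,W_h$.

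We may assume that $G-D$ has a component $B$ with more than $0.9n$ vertices. Put $Q_0=Q(B)$. The *height* of a vertex of $B$ is its distance from $Q_0$ in $G[B]$. A *tube* is a component of the subgraph induced by the vertices of height at least $t+3$.

**Claim 18.** *Some tube has at least $0.1n$ vertices.*

*Proof of the claim.* Suppose not. For each $v\in B$, fix a shortest path $P_v$ from $Q_0$ to $v$ in $G[B]$. The *stem* of $v$ consists of $Q_0$ and the vertices of $P_v$ of height at most $2t+3$. It has at most $3t+3$ vertices.

Each vertex of $B$ lies in fewer than $\delta h$ of the sets $N(Q(W_i))$. By averaging, there is an $i$ such that, for $R=Q(W_i)$, the set $N(R)$ meets the stems of at most $(3t+3)\delta n=0.1n$ vertices.

The vertices $v\in B$ for which $Q_0\cup V(P_v)$ avoids $N(R)$ lie in a single component of $G[W_i]-N(R)$. So there are at most $n/2$ of them. Hence, for more than $0.3n$ vertices $v$, the set $N(R)$ avoids the stem of $v$ but meets $P_v$. Two of these vertices, $v$ and $v'$, lie in different tubes.

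Let $p_1,\dots,p_{t+1}$ be the vertices of $P_v$ of heights $t+3,\dots,2t+3$, and put
$$Y=\bigl(V(P_v)\setminus\{p_1,\dots,p_{t+1}\}\bigr)\cup Q_0\cup V(P_{v'})\cup R.$$
The set $Y$ is connected: $Q_0$ joins the lower part of $P_v$ to $P_{v'}$, and $R$ joins $P_{v'}$ to the upper part of $P_v$.

The path $P_v$ is induced, and $R$ is anticomplete to the stem of $v$. Every vertex of $Q_0\cup V(P_{v'})$ has height at most $t+2$ or lies in the tube of $v'$. So $Y$ satisfies the conditions of Observation 16, a contradiction. ◁

Let $T$ be a tube with at least $0.1n$ vertices. Let $C$ be the component of $G[B]-N(Q_0)$ that contains $T$, and put $A=B\setminus C$. Then $A$ is connected and $|A|>0.4n$.

A *link* is a path in $C\setminus T$ whose first vertex has a neighbour in $A$ and whose last vertex has a neighbour in $T$. Its ends have heights $2$ and $t+2$, so it has at least $t+1$ vertices. Every $A$–$T$ path in $G-D$ contains a link.

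Let $Q'(W)$ consist of the first $t+1$ vertices of a shortest link contained in $W$, and let $Q'(W)=\varnothing$ if there is no such link. Let $D'\in\mathcal D$ $\delta$-spread $Q'$, as shown by $W'_1,\dots,W'_{h'}$.

Suppose that some link avoids $D'$, and let $p_1\cdots p_q$ be a shortest one. It is induced, only $p_1$ has a neighbour in $A$, and only $p_q$ has a neighbour in $T$. Fix $i$. As $W'_i$ contains this link, $Q'(W'_i)$ is the initial part of a link $P'=p'_1p'_2\cdots$.

If $P'$ were anticomplete to $\{p_2,\dots,p_t\}$, then Observation 16 would apply to
$$Y=A\cup V(P')\cup T\cup\{p_{t+2},\dots,p_q\}.$$
So some $p'_j$ is equal or adjacent to some $p_a$ with $2\le a\le t$. As $P'$ is a shortest link in $W'_i$, we have $j\le a+1\le t+1$. Thus $p_a\in N(Q'(W'_i))$.

This holds for every $i$. So one of $p_2,\dots,p_t$ lies in at least $h'/t>\delta h'$ of these sets, a contradiction.

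Hence $D'$ meets every link. Every component of $G-(D\cup D')$ therefore avoids $A$ or $T$, and so has at most $0.9n$ vertices. ∎

*Proof of Theorem 7.* Graphs with at most one vertex are solved directly.

For List 3-Colouring, compute $\mathcal P$ by Lemma 13 with $J=C_{2t}$, $m=t+1$ and $\delta$. Consider each valid precolouring that is the union of two compatible members of $\mathcal P$ and leaves only components with at most $0.9n$ vertices. Solve the components of its residual instance recursively. Accept if, for some such precolouring, all of them have solutions.

The algorithm accepts only yes-instances. Conversely, let $f$ be a solution. Apply Lemma 17 to the domains of the members of $\mathcal P$ that $f$ extends. This shows that $f$ extends one of the precolourings considered. The recursion has polynomial branching and depth $O(\log n)$, so it takes time $n^{O(\log n)}$.

For Weighted Independent Set, let $\ell=O(\log n)$ be given by Lemma 11 for $r=0$, $m=t+1$, $\delta$ and $d=\lfloor\log_2n\rfloor$. Consider each union $F$ of two $\ell$-definable sets such that all components of $G-F$ have at most $0.9n$ vertices. Solve these components recursively and take the union of their solutions. Return the best set found.

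Let $X$ be an optimal solution. By Lemma 11, we may apply Lemma 17 to the $\ell$-definable sets that avoid $X$. Hence one of the sets $F$ considered avoids $X$, and the algorithm is correct. It takes time $n^{O(\log^2n)}$. ∎

## 6 The Proof of Theorem 8

Call a graph *feasible* if it has treewidth at most $r$ and satisfies $\psi$. This property is expressible in CMSO$_2$. We use the finite-state form of Courcelle's theorem.

**Theorem 19** (see [11, 12]). *For every $b$, one can assign a* type *to each pair $(J,S)$, where $J$ is a graph of treewidth at most $r$ and $S$ is a sequence of at most $b$ distinct vertices of $J$, so that the following holds. There are finitely many types, and the type of a pair is computable in linear time. Moreover, if a graph is obtained by gluing $J$ to another graph along $S$, then replacing $(J,S)$ by a pair of the same type does not affect its feasibility.*

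*Proof of Theorem 8.* Order the vertices as $v_1,\dots,v_n$, and replace each weight $w(v_i)$ by $2^nw(v_i)+2^{i-1}$. Distinct sets now have distinct weights, and the new optimum is also optimal for the old weights. The algorithm will only return feasible sets, so we may assume that an optimum $X$ exists.

Compute $\mathcal F$ by Theorem 3 with $t=2$, and put $c=256rk$. A *state* is a pair $\sigma=(F,S)$, where $F$ is a union of at most three members of $\mathcal F$ (possibly of none), $S\subseteq F$ and $|S|\le3c$. A state is *true* if $S=F\cap X$. There are $n^{O(k^2d)}$ states.

**Reducing and combining lists.** Let $C$ be a union of components of $G-F$, and let $\mathcal L$ be a list of subsets of $C$. To *$\sigma$-reduce* $\mathcal L$, first discard each $Y$ for which $G[Y\cup S]$ has treewidth more than $r$. Then keep only the heaviest $Y$ for each type of $(G[Y\cup S],S)$.

**(3)** *If $\sigma$ is true and $X\cap C\in\mathcal L$, then $X\cap C$ survives the reduction.*

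Indeed, $X\cap C$ passes the treewidth test, and no edge joins $C$ to $X\setminus(C\cup S)$. If $Y$ has the same type as $X\cap C$, then $(X\setminus C)\cup Y$ induces a feasible graph by Theorem 19. As $X$ is optimal, $Y$ is not heavier than $X\cap C$. This proves (3).

To *$\sigma$-combine* lists for several components of $G-F$, start with $\{\varnothing\}$ and process the components one at a time. At each step, form all unions of a current set with a set in the list of the next component, and $\sigma$-reduce. Suppose that $\sigma$ is true and that each list contains the part of $X$ in its component. By (3), the result then contains the part of $X$ in the union of these components.

**The algorithm.** For each state $\sigma=(F,S)$ and each component $C$ of $G-F$, we keep a list $\mathcal L[\sigma,C]$ of subsets of $C$. Initially it is $\{\varnothing,C\}$ if $|C|=1$, and it is empty otherwise.

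We perform $2n$ rounds. In each round, for every pair $(\sigma,C)$ and every state $\sigma'=(F',S')$, we apply two rules, reading the lists of the previous round.

- **Restrict.** If $C$ is contained in a component $C'$ of $G-F'$, add $Y\cap C$ to $\mathcal L[\sigma,C]$ for each $Y\in\mathcal L[\sigma',C']$.
- **Assemble.** If $F\subseteq F'$, then $\sigma'$-combine the lists $\mathcal L[\sigma',C']$ over all components $C'\subseteq C$ of $G-F'$. Add $Y\cup(S'\cap C)$ to $\mathcal L[\sigma,C]$ for each resulting set $Y$.

At the end of the round, we $\sigma$-reduce each list $\mathcal L[\sigma,C]$. After the last round, we combine the lists of the state $(\varnothing,\varnothing)$ over all components of $G$. We return the heaviest resulting set that induces a feasible graph, or report that there is none.

The size of a reduced list is bounded in terms of $k$, $r$ and $\psi$. So the running time is $g(k)\cdot n^{O(k^2d)}$.

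**Correctness.** Fix a branch decomposition showing that $G$ has sim-width at most $k$. For each node $x$ other than the root, Theorem 3 gives a set $F_x\in\mathcal F$ that meets every edge leaving $V_x$ and satisfies $|F_x\cap X|\le c$. For the root, put $F_x=\varnothing$. Let $\sigma_x=(F_x,F_x\cap X)$.

**Claim 20.** *Let $x$ have height at most $j$, and let $C\subseteq V_x$ be a component of $G-F_x$. From the end of round $2j$ onwards, $X\cap C\in\mathcal L[\sigma_x,C]$.*

*Proof of the claim.* By (3), the correct set is never removed from the list of a true state. For a leaf, the claim holds by the initialization.

Let $x$ have children $y$ and $z$. Put $F'=F_x\cup F_y\cup F_z$ and $\sigma'=(F',F'\cap X)$. This is a true state.

Let $C'\subseteq C$ be a component of $G-F'$. By symmetry, assume that it meets $V_y$. No edge of $G-F_y$ leaves $V_y$, so $C'$ is contained in a component $C''\subseteq V_y$ of $G-F_y$. By induction and the rule Restrict, $X\cap C'\in\mathcal L[\sigma',C']$ after round $2j-1$.

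This holds for every such $C'$. Hence the rule Assemble adds $X\cap C$ to $\mathcal L[\sigma_x,C]$ in round $2j$. ◁

The root has height less than $n$. Applying Claim 20 to the root shows that the algorithm returns $X$. ∎

*Proof of Corollary 9.* For the first statement, take $d=\lfloor\log_2n\rfloor$ in Theorem 8.

For the second, note that every branch decomposition of the $s\times s$ grid has a cut with at least a third of the vertices on each side. This cut is crossed by $\Omega(s)$ edges, and by bounded degree $\Omega(s)$ of them are pairwise anticomplete. Sim-width does not increase under vertex deletion. Hence a class of bounded sim-width excludes some grid, which is a bipartite graph. Now apply Lemma 10 and Theorem 8. ∎

## 7 Conclusions

We showed that a bound on the number of pairwise anticomplete small connected sets lets us guess a hitting set together with the behaviour of a solution on it. For List 3-Colouring, this reduces the classification for $J$-free graphs to the case where $J$ is a path. For sim-width, it gives algorithms that need no decomposition.

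We finish with three open problems. By Theorem 4, a positive answer to the first would complete the dichotomy for 3-Colouring on $J$-free graphs. Our proof of Theorem 7 needs only polynomially many guesses per level, but the guesses accumulate over $O(\log n)$ levels.

**Open Problem 1.** Is List 3-Colouring polynomial-time solvable on $P_t$-free graphs for every $t$?

**Open Problem 2.** Does the second statement of Corollary 9 hold, still without a decomposition, if no split graph is excluded?

The last problem concerns a common generalization of $H$-graphs and the graphs in Theorem 6.

**Open Problem 3.** Is List 3-Colouring polynomial-time solvable, for every $s$, on graphs with no $s$ pairwise anticomplete holes?

## References

1. T. Abrishami, M. Chudnovsky, M. Pilipczuk, P. Rzążewski, S. Thomassé. Induced subgraphs of bounded treewidth and the container method. SODA 2021.
2. B. Bergougnoux, É. Bonnet, J. Duron. Mim-width is paraNP-complete. ICALP 2025.
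3. B. Bergougnoux, T. Korhonen, I. Razgon. New width parameters for Independent Set: one-sided-mim-width and neighbor-depth. WG 2023; arXiv:2302.10643.
4. M. Bonamy, É. Bonnet, H. Déprés, L. Esperet, C. Geniet, C. Hilaire, S. Thomassé, A. Wesolek. Sparse graphs with bounded induced cycle packing number have logarithmic treewidth. SODA 2023.
5. F. Bonomo, M. Chudnovsky, P. Maceli, O. Schaudt, M. Stein, M. Zhong. Three-coloring and list three-coloring of graphs without induced paths on seven vertices. Combinatorica, 2018.
6. F. Bonomo-Braberman, N. Brettell, N. Köhler, A. Munaro, D. Paulusma. Non-crossing $H$-graphs: a generalization of proper interval graphs admitting FPT algorithms. arXiv:2501.11192.
7. N. Bousquet, A. Lagoutte, S. Thomassé. Clique versus independent set. European J. Combin., 2014.
8. H. Chen, V. Dalmau. Beyond hypertree width: decomposition methods without decompositions. CP 2005.
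9. M. Chudnovsky, S. Huang, S. Spirkl, M. Zhong. List 3-coloring graphs with no induced $P_6+rP_3$. Algorithmica, 2021.
10. M. Chudnovsky, M. Pilipczuk, M. Pilipczuk, S. Thomassé. Quasi-polynomial time approximation schemes for the Maximum Weight Independent Set problem in $H$-free graphs. SODA 2020.
11. B. Courcelle. The monadic second-order logic of graphs I. Inform. and Comput., 1990.
12. B. Courcelle, J. Engelfriet. *Graph Structure and Monadic Second-Order Logic*. Cambridge University Press, 2012.
13. J. Dreier, N. Mählmann, S. Toruńczyk. First-order model checking on monadically dependent graph classes. arXiv:2611.08143.
14. F. V. Fomin, P. A. Golovach, J.-F. Raymond. On the tractability of optimization problems on $H$-graphs. Algorithmica, 2020.
15. P. Gartland, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk, P. Rzążewski. Finding large induced sparse subgraphs in $C_{>t}$-free graphs in quasipolynomial time. STOC 2021.
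16. P. A. Golovach, M. Johnson, D. Paulusma, J. Song. A survey on the computational complexity of coloring graphs with forbidden subgraphs. J. Graph Theory, 2017.
17. V. Jelínek, T. Klimošová, T. Masařík, J. Novotná, A. Pokorná. On 3-coloring of $(2P_4,C_5)$-free graphs. Algorithmica, 2022.
18. D. Y. Kang, O. Kwon, T. J. F. Strømme, J. A. Telle. A width parameter useful for chordal and co-comparability graphs. Theoret. Comput. Sci., 2017.
19. T. Klimošová, J. Malík, T. Masařík, J. Novotná, D. Paulusma, V. Slívová. Colouring $(P_r+P_s)$-free graphs. Algorithmica, 2020.
20. Y. Li, P. M. Long, A. Srinivasan. Improved bounds on the sample complexity of learning. J. Comput. System Sci., 2001.
21. S. Mengel. Lower bounds on the mim-width of some graph classes. Discrete Appl. Math., 2018.
22. S. Moran, A. Yehudayoff. Sample compression schemes for VC classes. J. ACM, 2016.
23. M. Pilipczuk, M. Pilipczuk, P. Rzążewski. Quasi-polynomial-time algorithm for Independent Set in $P_t$-free graphs via shrinking the space of induced paths. SOSA 2021.
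24. Induced packing treewidth IV. Finding sparse induced subgraphs. arXiv:2612.26707.
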